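# Semialgebraic regularity of totally nonnegative flag varieties, electrical networks and Ising models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rietsch and Williams proved that $(G/P)_{\ge0}$ is a CW complex, and Galashin, Karp and Lam proved that this complex is regular. We prove that it is regular in the semialgebraic category: every closed cell is semialgebraically homeomorphic to a simplex. The same holds for Kac–Moody flag varieties and for the wonderful compactification. The method also applies to the nonnegative orthogonal Grassmannian, which is the space of planar Ising models, and to the compactified space of electrical networks. For these two spaces it proves the regularity conjectures, which were open even topologically.

## 1. Introduction

Consider a decomposition $X=\bigsqcup_q C_q$ into semialgebraic cells, in which each $\overline{C_q}$ is a finite union of cells. We call it **semialgebraically regular** if for every $q$ there is a semialgebraic homeomorphism from a closed simplex onto $\overline{C_q}$ taking the open simplex onto $C_q$. Allowing arbitrary homeomorphisms gives the definition of a regular CW complex.

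### Previous results

Rietsch and Williams [RW] proved that $(G/P)_{\ge0}$ is a CW complex. Their glueing maps come from toric varieties and need not be injective on the boundary.

The strongest later results are topological regularity theorems. They are due to Galashin–Karp–Lam [GKL2] for $(G/P)_{\ge0}$, to Bao–He [BH2, BH3] for Kac–Moody groups, and to He–Xie [HX] for the wonderful compactification (see also Evens–Karp [EK]). These proofs use shellability and the topological Poincaré conjecture, and they give no control over the homeomorphisms.

Two closely related spaces have cells indexed by the matchings of $[2n]=\{1,\dots,2n\}$:

- Lam's compactified space $E_n$ of planar electrical networks [Lam].
- The nonnegative orthogonal Grassmannian $OG_{\ge0}(n,2n)$. Galashin and Pylyavskyy [GP] identified it with the closure of the space of boundary correlations of planar Ising models.

Both spaces are balls [GKL1, GP], and their common face poset is shellable [HK]. Their regularity is conjectured in [GP, Conjecture 9.1 and the discussion after it] and in [GKL2, §10].

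### New results

**Main Theorem.** *The standard cell decompositions of the following spaces are semialgebraically regular:*

1. *$(G/P)_{\ge0}$, for $G$ a split real reductive or symmetrizable Kac–Moody group and $P$ any standard parabolic subgroup;*
2. *the totally nonnegative part of the wonderful compactification of a split adjoint semisimple group;*
3. *$OG_{\ge0}(n,2n)$, for all $n$;*
4. *$E_n$, for all $n$.*

Parts (1) and (2) strengthen the regularity theorems above. Semialgebraic regularity is not a formal consequence of regularity. For example, by the double suspension theorem there are polyhedra that are topological balls but not PL balls, and these are not semialgebraically homeomorphic to a simplex. In parts (3) and (4), to my knowledge, topological regularity is itself new.

**Corollary.** *Let $Y$ be a closed cell in one of these spaces, and let $Q$ be its poset of cells.*

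*(a) There is a semialgebraic homeomorphism from the order complex $|Q|$ onto $Y$ taking each $|Q_{\le q}|$ onto $\overline{C_q}$. Every semialgebraic triangulation of $Y$ is a PL ball.*

*(b) $Y$ is homeomorphic to a simplex by a map that is Hölder continuous in both directions. In general "Hölder" cannot be replaced by "Lipschitz".*

*(c) There is a semialgebraic homeomorphism $E_n\to OG_{\ge0}(n,2n)$ taking each cell onto the cell with the same label.*

### Method and credit

The main tool is a comparison theorem for two compactifications of one manifold (Theorem 2.3). It replaces both shellability and the Poincaré conjecture. It is a semialgebraic relative of Cohen's theorem on simplicial maps with collapsible fibres [Coh].

Induction on links is used in [GKL2]. The idea of proving regularity by collapsing fibres is due to Hersh [Her] and Davis–Hersh–Miller [DHM], and it was applied to $G/P$ in [BH3]. For parts (1) and (2), the geometric input is taken from [BH2, BH3, HX]. Parts (3) and (4) need a new geometric argument, given in §§4–6.

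## 2. A comparison theorem

From now on all sets are semialgebraic, all maps are continuous and semialgebraic, and $\cong$ denotes semialgebraic homeomorphism. We use two classical theorems.

**(S1)** [Cos, Theorem 4.5] A compact set $X$ with a map $\rho:X\to\mathbb R$ has a semialgebraic triangulation in which $\rho$ is affine on each simplex. The triangulation can be chosen compatible with finitely many given subsets.

**(S2)** [SY] Compact polyhedra that are semialgebraically homeomorphic are PL homeomorphic.

We also use these standard facts of PL topology [RS, Chapters 2–3].

- The link of a point in a product is the join of the links.
- If the suspension of $\Lambda$ is a PL ball (resp. sphere), then so is $\Lambda$.
- In a PL manifold, a regular neighbourhood of the boundary is a collar, and a regular neighbourhood of a collapsible polyhedron is a ball.
- (Newman) The closure of the complement of a PL $m$-ball in a PL $m$-sphere is a PL ball.

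A compact set is *collapsible* if it is $\cong$ to a collapsible polyhedron. Points and arcs are collapsible.

The PL type of the link of $x\in X$ does not depend on the triangulation. To see this, attach a simplex of dimension greater than $\dim X$ at $x$ and apply (S2). The resulting PL homeomorphism must fix $x$, unless $x$ is isolated, in which case the link is empty. By triangulating compatibly with a compact neighbourhood, we also see that the link depends only on a neighbourhood of $x$.

A *pair* $(X,C)$ is a compact set $X$ with an open subset $C$. A point $x$ is **$d$-regular** if either

- $x\in C$ and its link is a PL $(d-1)$-sphere, or
- $x\notin C$ and its link is a PL $(d-1)$-ball.

The pair is a **$d$-manifold** if every point is $d$-regular. Equivalently, each triangulation of $X$ is a PL $d$-manifold with interior $C$. Products of manifolds are manifolds. The pair is a **$d$-ball** if it is $\cong$ to a $d$-simplex with its interior.

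**Lemma 2.1.** *Let $(X,C)$ be a pair, and let $\rho:X\to[0,\infty)$ have nonempty zero set $F$. For small $\varepsilon>0$, put $L=\rho^{-1}(\varepsilon)$.*

*(a) A point of $L$ that is $d$-regular for $(X,C)$ is $(d-1)$-regular for $(L,L\cap C)$.*

*(b) If $F=\{x\}$, then $L$ is $\cong$ to the link of $x$.*

*(c) If $(X,C)$ is a $d$-manifold and $F\subset X\setminus C$ is collapsible, then $(L,L\cap C)$ is a $(d-1)$-ball.*

*Proof.* Triangulate as in (S1), and take $\varepsilon$ smaller than every positive value of $\rho$ at a vertex. Then $N=\rho^{-1}[0,\varepsilon]$ is a regular neighbourhood of $F$ with frontier $L$. This gives (b).

A neighbourhood of $L$ is $\cong L\times(-1,1)$. So the link in $X$ of a point of $L$ is the suspension of its link in $L$. This gives (a).

In (c), $N$ is a $d$-ball. The set $N_0=N\cap\partial X$ is a regular neighbourhood of $F$ in $\partial X$, so it is a $(d-1)$-ball. Hence $L$, which is the closure of $\partial N\setminus N_0$, is a ball by Newman's theorem. Its interior is $L\cap C$ by (a). ∎

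The next lemma is a standard consequence of (S1).

**Lemma 2.2.** *A $d$-manifold $(X,C)$ with $C\cong\mathbb R^d$ is a $d$-ball.*

*Proof.* We may assume $d\ge1$. Let $h:C\to\mathbb R^d$ be a homeomorphism. Put $\rho=1/(1+\|h\|_\infty)$ on $C$ and $\rho=0$ on $\partial X$. This function is continuous because $h$ is proper. By (S1), for small $\varepsilon$ the set $\rho^{-1}[0,\varepsilon]$ is a regular neighbourhood of $\partial X$, hence a collar. Thus $X\cong\rho^{-1}[\varepsilon,1]$, and $h$ maps the latter set onto a cube. ∎

**Theorem 2.3 (Comparison).** *Let $(X,C)$ be a $d$-manifold and $(X',C')$ a pair. Let $f:X\to\mathbb R^N$ and $f':X'\to\mathbb R^N$ be maps, and let $h:C\to C'$ be a homeomorphism with $f'\circ h=f|_C$. Suppose that each $x\in X'\setminus C'$ is either $d$-regular or satisfies*

$$(*)\qquad f'^{-1}(z)=\{x\}\ \text{ and }\ f^{-1}(z)\text{ is collapsible},\qquad\text{where } z=f'(x).$$

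*Then $(X',C')$ is a $d$-manifold.*

*Proof.* We use induction on $d$. Points of $C'$ are $d$-regular because $C'\cong C$.

Let $x\in X'\setminus C'$ satisfy $(*)$, and put $F=f^{-1}(z)$. Since $h(F\cap C)\subset f'^{-1}(z)\cap C'=\emptyset$, the nonempty set $F$ lies in $\partial X$. In particular no such $x$ exists when $d=0$, which starts the induction.

For small $\varepsilon$, put
$$L=\{|f-z|=\varepsilon\}\subset X,\qquad L'=\{|f'-z|=\varepsilon\}\subset X'.$$
By Lemma 2.1, $(L,L\cap C)$ is a $(d-1)$-ball and $L'$ is the link of $x$. The map $h$ restricts to a homeomorphism $L\cap C\to L'\cap C'$.

The hypotheses of the theorem now hold for $L$ and $L'$ in dimension $d-1$. Indeed, regular points remain regular by Lemma 2.1(a). Condition $(*)$ is inherited because $L$ and $L'$ are the full preimages of the same sphere.

By induction, $(L',L'\cap C')$ is a $(d-1)$-manifold. Its interior is $\cong L\cap C\cong\mathbb R^{d-1}$, so it is a ball by Lemma 2.2. By (S2) it is a PL ball. Thus $x$ is $d$-regular. ∎

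Taking $f'$ to be the inclusion and applying Lemma 2.2 gives the following.

**Corollary 2.4.** *Let $(X,C)$ be a $d$-manifold with $C\cong\mathbb R^d$, and let $(X',C')$ be a pair. Suppose that $f:X\to X'$ restricts to a homeomorphism $C\to C'$ and has collapsible fibres over $X'\setminus C'$. Then $(X',C')$ is a $d$-ball.*

## 3. Flag varieties and the wonderful compactification

Let $G$ be a split real minimal Kac–Moody group of symmetrizable type. Its flag varieties depend only on the Cartan matrix. So this covers the reductive case, and we may assume that the simple roots and the simple coroots are linearly independent.

For $v\le w$ in the Weyl group $W$, let $R_{v,w}\subset G/B$ be the totally positive Richardson cell. Let $O_u=\dot uU^-B/B$, an open subset of $G/B$. We use the following results.

**(F1)** [MR, BH1] Let $d=\ell(w)-\ell(v)$. There is a homeomorphism $\mathbb R_{>0}^d\to R_{v,w}$ of the form $t\mapsto g_1\cdots g_{\ell(w)}B$, where each factor is some $\dot s_i$ or some $y_i(t_j)$. Moving a torus element through this product shows that $T_{>0}$ rescales each $t_j$ by a character.

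**(F2)** [BH2, Theorem B] We have $\overline{R_{v,w}}=\bigsqcup_{v\le v'\le w'\le w}R_{v',w'}$. This compact set lies in a finite-dimensional Schubert variety.

**(F3)** [BH2, Theorem A and §3.3] The cell $R_{v,w}$ lies in $O_u$ if $v\le u\le w$, and is disjoint from $O_u$ otherwise. In the first case, the Kazhdan–Lusztig isomorphism
$$O_u\to(B\dot uB/B)\times(B^-\dot uB/B)$$
maps $R_{v,w}$ onto $R_{v,u}\times R_{u,w}$.

**Proposition 3.1.** *The pair $(\overline{R_{v,w}},R_{v,w})$ is a $d$-ball.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. By Lemma 2.2 it suffices to show that every boundary point is $d$-regular.

For $v<u<w$, (F2) and (F3) give
$$\overline{R_{v,w}}\cap O_u\cong(\overline{R_{v,u}}\cap O_u)\times(\overline{R_{u,w}}\cap O_u),$$
compatibly with the open cells. By induction, all points of this set are $d$-regular. The only boundary points not covered by these sets are the vertices $\dot uB$ with $u\in\{v,w\}$.

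Fix such a $u$. Embed $G/B$ in $\mathbb P(V_\lambda)$ with $\lambda$ regular dominant. Then $O_u$ is the locus where the coordinate of weight $u\lambda$ is nonzero. So $\overline{R_{v,w}}\cap O_u$ is a closed subset of a finite-dimensional affine space with origin $\dot uB$.

The $u$-translate $\mu$ of a regular antidominant cocharacter acts on this affine space diagonally, with positive weights. Each $\mu(\mathbb R_{>0})$-orbit in $R_{v,w}$ therefore meets the sphere of radius $\varepsilon$ exactly once.

Let $L$ be the intersection of this sphere with $\overline{R_{v,w}}$, for small $\varepsilon$. Apply Lemma 2.1 to the norm truncated at $1$, extended by $1$ outside $O_u$. It shows that $L$ is the link of $\dot uB$, and that $(L,L\cap R_{v,w})$ is a $(d-1)$-manifold.

By (F1), $\mu(s)$ acts on $R_{v,w}$ by $t_j\mapsto s^{m_j}t_j$. Some $m_j$ is nonzero, since there are no fixed points. Then $\{t_j=1\}$ is another cross-section to the orbits, and sliding along orbits gives
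$$L\cap R_{v,w}\cong\{t_j=1\}\cong\mathbb R^{d-1}.$$
By Lemma 2.2, $L$ is a ball. ∎

**Proof of part (1).** Let $\pi:G/B\to G/P$ be the projection. The cells of $(G/P)_{\ge0}$ are the sets $\Pi_{v,w}=\pi(R_{v,w})$, where $v\le w$ and $w$ is minimal in $wW_P$. The map $R_{v,w}\to\Pi_{v,w}$ is a homeomorphism, and $\overline{\Pi_{v,w}}\setminus\Pi_{v,w}$ is a finite union of cells of lower dimension [BH2].

Bao and He [BH3, §5] prove the following. Each fibre of $\overline{R_{v,w}}\to\overline{\Pi_{v,w}}$ is the translate, by an element of $G$, of a finite subcomplex $K$ of $(G/B)_{\ge0}$. Moreover, the face poset of $K$ has an acyclic matching with exactly one unmatched element.

Such a matching reduces $K$ to a vertex by successively removing a maximal cell together with a free facet [Cha]. Triangulate $K$ compatibly with its cells. By Proposition 3.1 and (S2), all closed cells are PL balls. By Newman's theorem, each removal is then an elementary PL collapse. So the fibres are collapsible, and Corollary 2.4 applies. ∎

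**Proof of part (2).** He and Xie [HX, Theorems 0.1 and 0.2] prove that closures of cells are unions of cells, and they construct a *positive Bruhat atlas*. This is a cover of the wonderful compactification by open charts $O$, each with an algebraic embedding $\phi$ into a Kac–Moody flag variety. Every cell $C$ that meets $O$ lies in $O$, and $\phi(C)$ is a totally positive Richardson cell $R$.

Let $x\in\overline C$, and choose a chart $O\ni x$. Then $O$ meets $C$. The set $\phi(\overline C\cap O)$ is locally compact and dense in $\overline R$, hence open in $\overline R$. So $(\overline C,C)$ is locally $\cong(\overline R,R)$, and it is a manifold by Proposition 3.1. Since $C\cong R\cong\mathbb R^d$, Lemma 2.2 applies. ∎

## 4. Cell complexes indexed by matchings

We prove parts (3) and (4) together from a short list of axioms. The axioms are checked in §§5–6.

Let $P_n$ be the set of perfect matchings of $[2n]$, drawn as chords of a disc. Let $\operatorname{cr}(\tau)$ be the number of crossing pairs of chords. For $1\le i\le 2n-1$, exactly one of the following holds:

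- $\tau$ has a **cup** at $i$, meaning that $\{i,i+1\}$ is a chord;
- $\tau$ is **crossed** at $i$, meaning that the chords at $i$ and $i+1$ cross;
- $\tau$ is **uncrossed** at $i$, meaning that these chords are distinct and do not cross.

Let $s_i\tau$ be the result of swapping the endpoints $i$ and $i+1$. If $\tau$ is uncrossed at $i$, then $s_i\tau$ is crossed at $i$ and has one more crossing. For $\nu\in P_{n-1}$, let $c_i\nu\in P_n$ be obtained by inserting a cup at $i$.

We regard $[0,\infty]$ as a compact semialgebraic interval via $t\mapsto1/(1+t)$. Fix one of the two operations
$$s\oplus t=s+t,\qquad s\oplus t=s\sqrt{1+t^2}+t\sqrt{1+s^2},$$
with $s\oplus\infty=\infty\oplus s=\infty$. The second is ordinary addition in the coordinate $\operatorname{arsinh}t$.

**Definition.** A **medial tower** is a sequence of compact sets $X_n=\bigsqcup_{\tau\in P_n}C_\tau$, $n\ge1$. We require that $X_1$ is a point, and that $\overline{C_\tau}\setminus C_\tau$ is a union of pieces with fewer crossings than $\tau$. For $n\ge2$ and $1\le i\le2n-1$, we require maps
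$$c_i:X_{n-1}\to X_n,\qquad u_i:[0,\infty]\times X_n\to X_n,\quad(t,x)\mapsto u_i(t)x,$$
with the following properties.

- **(A1)** $c_i$ is injective, and $c_i(C_\nu)=C_{c_i\nu}$.
- **(A2)** $u_i(0)=\mathrm{id}$, $u_i(s)u_i(t)=u_i(s\oplus t)$, and $u_i(t)c_i=c_i$. If $|i-j|\ge2$, then $u_i(s)$ and $u_j(t)$ commute.
- **(A3)** If $\sigma$ is uncrossed at $i$, then $u_i$ restricts to a bijection $(0,\infty)\times C_\sigma\to C_{s_i\sigma}$.
- **(A4)** $u_i(t)c_{i+1}=u_{i+1}(1/t)c_i$ for $1\le i\le 2n-2$.

We apply the words cup, crossed and uncrossed to points through their matchings. A map $A\to C$ is a *trivial projection* if some homeomorphism $A\cong C\times(0,1)^k$, $k\ge0$, turns it into the first projection.

**Lemma 4.1.** *In a medial tower, the following hold.*

*(a) A point with a cup at $i$ is fixed by every $u_i(t)$. Every other point is uniquely of the form $u_i(t)x_0$, with $t\in[0,\infty)$ and $x_0$ uncrossed at $i$. Every point $u_i(\infty)x$ has a cup at $i$.*

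*(b) The bijection in (A3) is a homeomorphism, and $u_i([0,\infty]\times\overline{C_\sigma})=\overline{C_{s_i\sigma}}$.*

*(c) For every $\mu$ and $i$, the map $u_i$ restricted to $(0,\infty)\times C_\mu$ is a trivial projection onto a piece $C_{\mu'}$.*

*Proof.* (a) The first two statements follow from (A1)–(A3). They show that the common fixed points of the $u_i(t)$ are exactly the points with a cup at $i$. The point $u_i(\infty)x$ is fixed, by (A2).

(b) By (a), for finite $t$ the map $u_i(t)$ adds at most one crossing, and the image of $u_i(\infty)$ misses $C_{s_i\sigma}$. So the preimage of $C_{s_i\sigma}$ in the compact set $[0,\infty]\times\overline{C_\sigma}$ is exactly $(0,\infty)\times C_\sigma$. The restriction to this preimage is a closed continuous bijection, hence a homeomorphism. The second claim follows from compactness and density.

(c) If $\mu$ is uncrossed at $i$, use (b). If $\mu$ has a cup at $i$, the map is the projection to $C_\mu$. If $\mu$ is crossed at $i$, then (b) identifies the map with
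$$(s,t,y)\mapsto(s\oplus t,y),\qquad s,t>0,\ y\in C_{s_i\mu}.$$
This is a trivial projection, with fibre coordinate $s/(s\oplus t)$. ∎

**Theorem 4.2.** *In a medial tower, $(\overline{C_\tau},C_\tau)$ is a ball of dimension $d=\operatorname{cr}(\tau)$.*

*Proof.* We use induction on $d$, and for fixed $d$ on $n$. The case $n=1$ is trivial. If $\tau$ has a cup, then (A1) reduces the claim to $X_{n-1}$.

Otherwise choose a chord $\{a,b\}$, $a<b$, with $b-a$ minimal. Then $b\ge a+2$, and each $j$ with $a<j<b$ is matched outside $[a,b]$. Move the endpoint $a$ to the right, past $a+1,\dots,b-1$. Each step removes one crossing, and we end at a matching $c_{b-1}\nu$.

In particular, $\sigma=s_a\tau$ is uncrossed at $a$ and has $d-1$ crossings. Put
$$Y=\overline{C_\sigma},\qquad \kappa=u_a(\infty)|_Y .$$
By induction, $(Y,C_\sigma)$ is a $(d-1)$-ball. We will show that the mapping cylinder of $\kappa$ is a manifold, and that $\overline{C_\tau}$ is obtained from it by collapsing arcs.

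**Step 1: $\kappa|_{C_\sigma}$ is a trivial projection onto a piece $C_\eta$.**

By Lemma 4.1(b), the map
$$\Theta(t,y)=u_{a+1}(t_{a+1})\cdots u_{b-2}(t_{b-2})\,c_{b-1}(y)$$
is a homeomorphism $(0,\infty)^{b-a-2}\times C_\nu\to C_\sigma$. The product of the $u$'s is empty if $b=a+2$.

Apply (A4) to the last two factors, commute the new factor to the left, and repeat. This gives
$$\Theta(t,y)=u_{b-1}(1/t_{b-2})\cdots u_{a+2}(1/t_{a+1})\,c_{a+1}(y).$$
The map $u_a(\infty)$ commutes with each $u_j$ in this formula. Also $u_a(\infty)c_{a+1}=u_{a+1}(0)c_a=c_a$ by (A4). Hence
$$\kappa\,\Theta(t,y)=u_{b-1}(1/t_{b-2})\cdots u_{a+2}(1/t_{a+1})\,c_a(y).$$
By (A1) and repeated use of Lemma 4.1(c), this is a trivial projection onto some $C_\eta$.

Fix a trivialization $\psi:C_\eta\times(0,1)^k\to C_\sigma$ of $\kappa$. Each step in Lemma 4.1(c) adds at most one crossing, so $\operatorname{cr}(\eta)\le d-1$. By induction, $Z=\overline{C_\eta}=\kappa(Y)$ is a ball with interior $C_\eta$. Its dimension is $d-1-k$.

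**Step 2: the mapping cylinder of $\kappa$ is a $d$-manifold.**

Regard $X_n$ as a subset of a Euclidean space, and set
$$M=\{(\kappa(y),s,sy):y\in Y,\ 0\le s\le1\}.$$
Let $M^\circ$ be the open subset where $y\in C_\sigma$ and $0<s<1$. Then $M^\circ\cong\mathbb R^d$. The part of $M$ where $s>0$ is $\cong Y\times(0,1]$, so all its points are $d$-regular.

Let $\Delta=\{(s,w)\in\mathbb R\times\mathbb R^k:0\le w_j\le s,\ 0\le s\le1\}$. This is a convex polytope of dimension $k+1$, so $Z\times\Delta$ is a $d$-manifold.

Both $Z\times\Delta$ and $M$ map to $Z\times[0,1]$ by forgetting the last component. The map
$$C_\eta\times\operatorname{int}\Delta\to M^\circ,\qquad(z,s,w)\mapsto(z,s,s\,\psi(z,w/s)),$$
is a homeomorphism over $Z\times[0,1]$. Over each point $(z,0)$, both spaces have a one-point fibre. So the points of $M$ with $s=0$ satisfy $(*)$, and Theorem 2.3 shows that $(M,M^\circ)$ is a $d$-manifold.

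**Step 3: collapsing arcs.**

Put $t=(1-s)/s$. The map $(y,s)\mapsto u_a(t)y$ equals $\kappa(y)$ at $s=0$, so it descends to a map $\Phi:M\to\overline{C_\tau}$. By Lemma 4.1(b), $\Phi$ is surjective and restricts to a homeomorphism $M^\circ\to C_\tau$. We compute the fibre over a point $x$, using Lemma 4.1(a).

Suppose $x$ has a cup at $a$. For finite $t$, the equation $u_a(t)y=x$ forces $y=x$. So the fibre is the arc $\{(x,s,sx):0\le s\le1\}$ if $x\in Y$, and the point $(x,0,0)$ otherwise.

Suppose $x$ has no cup at $a$. Write $x=u_a(t_0)x_0$ with $x_0$ uncrossed at $a$. The fibre lies in $\{s>0\}$. It consists of the pairs $(y,t)$ with
$$y=u_a(t')x_0\in Y,\qquad t\oplus t'=t_0 .$$
All points $u_a(t')x_0$ with $0<t'<\infty$ lie in a single piece, and $Y$ is a closed union of pieces. So the nonempty set of allowed values of $t'$ is either $\{0\}$ or $[0,t_0]$. The fibre is again a point or an arc.

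Corollary 2.4 now shows that $(\overline{C_\tau},C_\tau)$ is a $d$-ball. ∎

## 5. The nonnegative orthogonal Grassmannian

Let
$$X_n=OG_{\ge0}(n,2n)=\{V\in Gr_{\ge0}(n,2n):\Delta_I(V)=\Delta_{[2n]\setminus I}(V)\text{ for all }I\}.$$

We use the following facts from [GP, §5]. The positroid cells that meet $X_n$ are those whose permutation is a fixed-point-free involution $\tau\in P_n$. The intersections with $X_n$ are the cells $C_\tau$. The closure of $C_\tau$ is the union of the cells below $\tau$ in the uncrossing order, so the additional cells have fewer crossings.

By the definition of the permutation of a positroid cell, for $V\in C_\tau$ the columns indexed by an interval $[p,q]$ have rank
$$q-p+1-\#\{\text{chords of }\tau\text{ with both ends in }[p,q]\}.\tag{5.1}$$

**The maps.** Let $b_1,\dots,b_{2n}$ be the standard basis. Let $g_i(\theta)$ act on $\langle b_i,b_{i+1}\rangle$ by
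$$\begin{pmatrix}\cosh\theta&\sinh\theta\\ \sinh\theta&\cosh\theta\end{pmatrix}$$
and fix the other basis vectors. These are the boundary operators of [GP]. Put $u_i(t)=g_i(\theta)$ with $t=\sinh\theta$, and use the second operation $\oplus$.

For an $(n-1)$-subset $S$ of $[2n]\setminus\{i,i+1\}$, put
$$(A_S,B_S)=(\Delta_{S\cup i},\Delta_{S\cup(i+1)}).$$
The map $g_i(\theta)$ acts on each vector $(A_S,B_S)$ by the matrix above, and it fixes all other Plücker coordinates. Let $S'$ be the complement of $S$ in $[2n]\setminus\{i,i+1\}$. Then $(A_{S'},B_{S'})=(B_S,A_S)$ on $X_n$. Hence $g_i(\theta)$ preserves the equations of $X_n$ for all $\theta$, and it preserves $X_n$ for $\theta\ge0$.

Some $(A_S,B_S)$ is nonzero. Otherwise every basis of the matroid of $V$ would contain both or neither of $i,i+1$. By complementation both kinds would occur, contradicting basis exchange.

Divide the Plücker vector of $g_i(\theta)V$ by $\cosh\theta$, and put $r=\tanh\theta=t/\sqrt{1+t^2}$. The pairs become $(A_S+rB_S,\ rA_S+B_S)$, and the other coordinates are multiplied by $\sqrt{1-r^2}$. This vector is nonzero for all $r\in[0,1]$. So $u_i$ extends to a map $[0,\infty]\times X_n\to X_n$.

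For $V_0\in X_{n-1}$, insert two zero coordinates in positions $i,i+1$, negate the later coordinates, and add the line spanned by $b_i+b_{i+1}$. Call the result $c_iV_0$. It has $A_S=B_S=\Delta_S(V_0)$, and its other Plücker coordinates vanish. So $c_i$ is an injection into $X_n$. By (5.1), it sends $C_\nu$ into $C_{c_i\nu}$.

Axiom (A2) is now immediate for finite parameters, and it follows in general by continuity.

**Axioms (A1) and (A3).** Define
$$\beta(V)=\min\{B_S/A_S:A_S>0\}.$$
The set of vectors $(A_S,B_S)$ is symmetric under swapping the two coordinates, so $\beta(V)\in[0,1]$. There are three cases.

*Case $\beta(V)=1$.* Then $A_S=B_S$ for all $S$, so every $g_i(\theta)$ fixes $V$. Thus $V$ is the sum of its intersections with the eigenspaces of $g_i(\theta)$. Since some $A_S=B_S$ is positive, $V$ contains $b_i+b_{i+1}$ and does not contain $b_i-b_{i+1}$. Hence $V=c_iV_0$ for some $V_0\in X_{n-1}$, and $V$ has a cup at $i$.

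*Case $\beta(V)=0$.* Let $V\in C_\sigma$ and $\theta>0$. The map $g_i(\theta)$ preserves the rank of each interval that contains both or neither of $i,i+1$. By (5.1) and inclusion–exclusion, these ranks determine the matching up to swapping $i$ and $i+1$. So $g_i(\theta)V$ lies in $C_\sigma$ or in $C_{s_i\sigma}$.

Some $B_S$ vanishes at $V$ and is positive at $g_i(\theta)V$, so the positroid cell changes. Hence $s_i\sigma\ne\sigma$ and $g_i(\theta)V\in C_{s_i\sigma}$. Letting $\theta\to0$ gives $V\in\overline{C_{s_i\sigma}}$. Therefore $\operatorname{cr}(\sigma)<\operatorname{cr}(s_i\sigma)$, and $\sigma$ is uncrossed at $i$.

*Case $0<\beta(V)<1$.* The matrix $g_i(\theta)$ sends slope $\tanh\varphi$ to slope $\tanh(\varphi+\theta)$. So $V=g_i(\theta)V_1$ for a unique $\theta>0$ and a unique $V_1\in X_n$ with $\beta(V_1)=0$, namely for $\tanh\theta=\beta(V)$. By the previous case, $V$ is crossed at $i$.

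These three cases are therefore exactly the cup, uncrossed and crossed cases. The first gives the surjectivity in (A1). The other two give (A3).

**Axiom (A4).** Both $c_i$ and $c_{i+1}$ replace the old index $i$ by the block $\{i,i+1,i+2\}$. Write $[1],[12],\dots$ for subsets of this block, and put $p=\sqrt{1+t^2}$. The table records the effect of each map on a Plücker basis vector, according to whether that vector contains the old index $i$.

| Map | $i$ absent | $i$ present |
|---|---|---|
| $c_{i+1}$ | $[2]+[3]$ | $[12]+[13]$ |
| $u_i(t)c_{i+1}$ | $t[1]+p[2]+[3]$ | $[12]+p[13]+t[23]$ |
| $c_i$ | $[1]+[2]$ | $[13]+[23]$ |
| $u_{i+1}(1/t)c_i$ | $[1]+\frac pt[2]+\frac1t[3]$ | $\frac1t[12]+\frac pt[13]+[23]$ |

The second row is $t$ times the fourth. This proves (A4) for $0<t<\infty$, and continuity gives the endpoints.

So $(X_n)$ is a medial tower, and Theorem 4.2 proves part (3). ∎

## 6. Electrical networks

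Let $\mathcal V_n$ be the real vector space whose basis is the set of noncrossing matchings of $[2n]$. The space $E_n\subset\mathbb P(\mathcal V_n)$ is the closure of the set of grove vectors of circular planar networks. We recall two results of Lam, stated in terms of medial graphs.

**(E1)** [Lam, §4] We have $E_n=\bigsqcup_{\tau\in P_n}E_\tau$, and the closure order is the uncrossing order. The cells are parametrized as follows.

Draw $\tau$ as a *lensless* diagram $D$: no strand crosses itself, and two strands cross at most once. At each crossing $c$, give one of the two smoothings weight $t_c>0$ and the other weight $1$. Let $L(D,t)\in\mathcal V_n$ be the weighted sum of the noncrossing matchings produced by the smoothings of $D$ that have no closed loop. These smoothings are the groves of the corresponding critical cactus network. Then $t\mapsto[L(D,t)]$ is a bijection
$$(0,\infty)^{\operatorname{cr}(\tau)}\to E_\tau.$$

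**(E2)** [Lam, §5] Label by $j$ the boundary arc between the endpoints $j$ and $j+1$, modulo $2n$. A noncrossing matching $\pi$ cuts the disc into $n+1$ regions. A *transversal* of $\pi$ is a set of arcs containing exactly one arc from each region. Define a linear map
$$\omega:\mathcal V_n\to\textstyle\bigwedge^{n+1}\mathbb R^{2n},\qquad\omega(\pi)=\sum_{J\text{ transversal}}b_J,$$
where $b_J$ is the wedge of the $b_j$, $j\in J$, in increasing order. Then $\omega$ induces an embedding of $E_n$ in $Gr_{\ge0}(n+1,2n)$. Lam uses the complementary $(n-1)$-subsets, and the two forms are equivalent by Grassmann duality.

**The maps.** Extend $c_i$ linearly. Let $e_i$ be the Temperley–Lieb operator with loop value $0$. It kills matchings with a cup at $i$. On any other matching, it joins the two strands ending at $i$ and $i+1$, and then inserts a cup at $i$. Thus
$$e_i^2=0,\quad e_ic_i=0,\quad e_ie_j=e_je_i\ \ (|i-j|\ge2),\quad e_ic_{i+1}=c_i,\quad e_{i+1}c_i=c_{i+1}.$$

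For finite $t$, put $u_i(t)=1+te_i$, and use $s\oplus t=s+t$. The relations above give (A2), and they give (A4) because
$$(1+te_i)c_{i+1}=c_{i+1}+tc_i=t\,(1+t^{-1}e_{i+1})c_i .$$

Adding a cup to $D$ applies $c_i$ to $L(D,t)$. Adding a crossing of weight $t'$ next to the endpoints $i,i+1$ applies $u_i(t')$. The latter operation keeps $D$ lensless when its matching is uncrossed at $i$. So (E1) gives (A1) and (A3). It follows that $u_i(t)$ preserves $E_n$.

It remains to extend $u_i$ continuously to $t=\infty$. The identities (A2) and (A4) will then extend by continuity.

**Lemma 6.1.** *Set $u_i(\infty)[L]=[e_iL]$ if $e_iL\ne0$, and $u_i(\infty)[L]=[L]$ otherwise. Then $u_i$ is continuous on $[0,\infty]\times E_n$.*

*Proof.* The value at $\infty$ is the pointwise limit, so it lies in $E_n$. Continuity is clear except at points $(\infty,[L_0])$ with $e_iL_0=0$. Rotation by two steps preserves $E_n$, so we may assume $2\le i\le2n-1$.

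Normalize $L$ to have nonnegative coefficients with sum $1$. Let $m(L)$ be the sum of its coefficients on matchings without a cup at $i$. This is also the sum of the coefficients of $e_iL$.

Let $\iota_j$ denote contraction with $b_j^*$. Put $\iota=\iota_{i-1}+\iota_{i+1}$ and $\mathsf E=b_i\wedge\iota(\cdot)$. We claim that
$$b_i\wedge\omega(\pi)=0\quad\text{and}\quad\iota\,\omega(\pi)=0\qquad\text{if $\pi$ has a cup at $i$},\tag{6.1}$$
$$\mathsf E\,\omega(\pi)=\omega(e_i\pi)\qquad\text{for all }\pi.\tag{6.2}$$

Suppose $\pi$ has a cup at $i$. Then every transversal contains $i$, and the arcs $i-1$ and $i+1$ lie in one region. Exchanging $i-1$ with $i+1$ pairs off the terms of $\iota\,\omega(\pi)$. The paired terms have opposite signs, since $i$ lies between the two indices. This proves (6.1), and also (6.2) for such $\pi$.

Otherwise the arcs $i-1,i,i+1$ lie in three distinct regions $R_-,R,R_+$. In $e_i\pi$ these are replaced by the regions $R_-\cup R_+$, $R\setminus\{i\}$ and $\{i\}$. Let $S$ be an $n$-set not containing $i$. If $S\cup\{i\}$ is a transversal of $e_i\pi$, then exactly one of $S\cup\{i-1\}$ and $S\cup\{i+1\}$ is a transversal of $\pi$. If it is not, then neither is. This proves (6.2).

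Now let $\Omega=\omega(L)$, which is decomposable by (E2). The Plücker relations say that
$$\sum_j(b_j\wedge\Omega)\otimes\iota_j\Omega=0.$$
Apply $\iota$ to the first tensor factor and $b_i\wedge(\cdot)$ to the second. The Leibniz rule for contraction gives
$$\Omega\otimes\mathsf E\Omega-\mathsf E\Omega\otimes\Omega=-\sum_j(b_j\wedge\iota\,\Omega)\otimes\iota_j(b_i\wedge\Omega).\tag{6.3}$$

By (6.1), both $\iota\,\Omega$ and $b_i\wedge\Omega$ are $O(m(L))$. So the right side of (6.3) is $O(m(L)^2)$.

Each $\omega(\pi)$ is nonzero and has nonnegative coordinates. Together with (6.2), this gives $|\Omega|\ge c$ and $|\mathsf E\Omega|\ge c\,m(L)$, for a constant $c>0$ depending only on $n$.

When $m(L)>0$, (6.3) therefore shows that the angle between the nonnegative vectors $\Omega$ and $\mathsf E\Omega$ is $O(m(L))$. The same bound holds for the angle between $\Omega$ and
$$\omega(u_i(t)L)=\Omega+t\,\mathsf E\Omega,$$
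uniformly in $t\in[0,\infty]$. When $m(L)=0$, every $u_i(t)$ fixes $[L]$.

If $L\to L_0$, then $m(L)\to0$. Since $\omega$ embeds $E_n$, it follows that $u_i(t)[L]\to[L_0]$ uniformly in $t$. ∎

The extended map has a semialgebraic graph. So $(E_n)$ is a medial tower, and Theorem 4.2 proves part (4). This completes the proof of the Main Theorem. ∎

## 7. Proof of the Corollary

(a) Construct the homeomorphism one cell at a time, in order of dimension. The complex $|Q_{\le q}|$ is the cone on $|Q_{<q}|$. By the Main Theorem, $\overline{C_q}$ is semialgebraically the cone on its boundary. So the homeomorphism already built on $|Q_{<q}|$ extends by coning. The statement about triangulations follows from (S2).

(b) Continuous semialgebraic maps on compact sets are Hölder, by the Łojasiewicz inequality. For the second statement, take $G=SL_3$ and $P=B$. In the chart $U^-$, the closed top cell is
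$$\{(x,y,z):x,y\ge0,\ 0\le z\le xy\}.$$
Its intersection with the ball of radius $r$ about the origin has volume $O(r^4)$. In a bi-Lipschitz image of a 3-simplex, this volume would be at least a constant times $r^3$.

(c) Both spaces have the uncrossing order on $P_n$ as their face poset, and each is the closure of its top cell. Apply (a) to both. ∎
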